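\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
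\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\title[Central $L$-values over solvable extensions]{On the central $L$-values of abelian varieties with complex multiplication over extensions with a given solvable Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety with complex multiplication, defined over a totally real field $k$, with $L(A/k,1)\neq 0$. Under a condition on the torsion points of $A$, we prove that every finite solvable group is the Galois group of infinitely many extensions $F/k$ with $L(A/F,1)\neq 0$. For modular elliptic curves, with or without complex multiplication, we prove the same for every semiabelian group. The main tool is a lower bound for the $p$-adic valuation of an alternating sum of $L$-values over a family of non-abelian $p$-extensions.
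\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a totally real number field and $A$ an abelian variety over $k$. For a finite extension $F/k$, we write $L(A/F,s)$ for the complex $L$-series of $A$ over $F$. The conjecture of Birch and Swinnerton-Dyer predicts that $A(F)$ is finite exactly when $L(A/F,1)\neq 0$. By a theorem of Shafarevich, every finite solvable group is a Galois group over $k$, and one is led to the following problem.

\begin{question}\label{q}
Suppose that $L(A/k,1)\neq 0$, and let $G\neq 1$ be a finite solvable group. Are there infinitely many Galois extensions $F/k$ with group $G$ such that $L(A/F,1)\neq 0$?
\end{question}

For an elliptic curve over $\Q$ and $G$ of prime order, this is a weak form of the conjectures of Goldfeld and of David--Fearnley--Kisilevsky \cite{DFK}. The case of order $2$ is classical (see \cite{FH}), and large prime orders were treated in \cite{FKK}. Building on the horizontal $p$-adic $L$-functions of Kriz and Nordentoft \cite{KN}, Fischer and Nordentoft \cite{FN} have recently answered the question for abelian groups $G$, when $A$ is a modular abelian variety over $\Q$ and the prime factors of $\#G$ are large, or when $A$ is an elliptic curve over $\Q$ with no rational isogeny of prime degree. The analogous problem for Mordell--Weil groups has been studied by descent, for instance in \cite{MR} and \cite{PR}. The non-vanishing results just quoted all concern twists by characters of the ground field.

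In this paper we consider non-abelian groups. We say that a prime number $p$ is \emph{admissible} for $A$ if some element of $\Gal(\overline{k}/k(\bmu_p))$ fixes no non-zero point of $A[p]$. For an elliptic curve, this just means that there is no point of order $p$ defined over $k(\bmu_p)$ (see Lemma \ref{lemB1} of Appendix B).

We begin with elliptic curves. A finite group is \emph{semiabelian} if it is trivial, or is generated by an abelian normal subgroup together with a proper semiabelian subgroup. Examples are the dihedral and generalised quaternion groups, $A_4$, $S_4$, and all iterated wreath products of abelian groups. In Section 3, we prove:

\begin{thm*}
Let $E$ be a modular elliptic curve over $k$ with $L(E/k,1)\neq 0$. Let $G\neq 1$ be a semiabelian group such that every prime factor of $\#G$ is admissible for $E$. Then there are infinitely many totally real Galois extensions $F/k$ with group $G$ and $L(E/F,1)\neq 0$.
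\end{thm*}

If $[F:\Q]$ is odd, or $E$ has a prime of multiplicative reduction, then $E(F)$ and $\Sha(E/F)$ are finite for these fields, by \cite[Theorem A]{Zhang}.

Many solvable groups are not semiabelian, the smallest being $\mathrm{SL}_2(\F_3)$. For varieties with complex multiplication, we can treat them all, in every dimension. Our main result, proved in Section 4, is:

\begin{thm*}
Let $A$ be a geometrically simple abelian variety over $k$ with complex multiplication over $\overline{k}$, and suppose that $L(A/k,1)\neq 0$. Let $G\neq 1$ be any finite solvable group such that every prime factor of $\#G$ is admissible for $A$. Then there are infinitely many totally real Galois extensions $F/k$ with group $G$ and $L(A/F,1)\neq 0$.
\end{thm*}

The prime $2$ is allowed, and nothing is assumed about the reduction of $A$ at the primes dividing $\#G$, or about the valuation of the algebraic part of $L(A/k,1)$ at them. Every prime is admissible for the Jacobian of $y^2=x^\ell+a$ over $\Q$, if $\ell$ is an odd prime and at least two primes not dividing $2\ell$ divide the integer $a$ exactly once (Lemma \ref{lemB2}). Thus Question \ref{q} is settled in full for these Jacobians. We do not settle it when $\#G$ has an inadmissible prime factor, nor for curves without complex multiplication and groups which are not semiabelian.

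Both theorems reduce to split embedding problems whose kernel is a $p$-group $P$. We construct solutions $F_I$ indexed by the non-empty subsets $I$ of $\{1,\dots,m\}$, and show that the alternating sum of their imprimitive $L$-values is divisible by a power of $p$ which grows with $m$. The term $I=\emptyset$ has bounded valuation, so some other term is non-zero. Summing imprimitive $L$-values over abelian twists in order to gain powers of $p$ goes back to Zhao \cite{Zhao} for $p=2$, and was carried out for $p=3$ by Kezuka \cite{Ke}. The use of such integrality to propagate non-vanishing, and the choice of auxiliary primes, are due to Kriz and Nordentoft \cite{KN}. From \cite{FN} we take the device of multiplying over all characters and treating one prime at a time. Section 3 adapts these ideas to Hilbert modular forms.

The new point is the case of non-abelian $P$. We embed $P$ in a unitriangular group, which is a product of abelian normal subgroups. In the direction of each of these subgroups, the $L$-values vary by abelian twists over some auxiliary field. The auxiliary fields depend on $m$, so we need a bound for denominators which is uniform in the field, and this is where complex multiplication is used. We obtain it by Katz's method of Hilbert Eisenstein series \cite{Katz}, which was used in \cite{Bo} and \cite{Kim} to prove non-abelian congruences of a different kind at ordinary primes. We also need a form of Shafarevich's theorem with restricted ramification, which is proved in Appendix A.

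\section{Split Embedding Problems.}

Throughout, $A$ is either a modular elliptic curve over $k$, or a geometrically simple abelian variety over $k$ with complex multiplication, and $L(A/k,1)\neq 0$. We write $G_F=\Gal(\overline{k}/F)$.

In the case of complex multiplication, let $K$ be the field of definition of the endomorphisms of $A$. It is the compositum of $k$ and the reflex field, and so is a CM field, Galois over $k$. The group $\Gal(K/k)$ acts faithfully on the field $\mathrm{End}(A_{\overline{k}})\otimes\Q$, hence freely on its complex embeddings. By the theory of complex multiplication \cite[\S\S 8.5, 19]{Shi}, the $\ell$-adic representation of $A$ is therefore a sum of representations induced from Hecke characters $\lambda$ of $K$, one for each orbit. The infinity type of each $\lambda$ is a CM type of $K$. We fix an integer $N\geqslant 3$ divisible by the bad primes of $A$ and by the conductors of these characters. When we treat modular elliptic curves, we put $K=k$ and only ask that $N$ be divisible by the bad primes.

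Fix a finite solvable group $G$ such that all prime factors of $\#G$ are admissible. Let $k_0$ be the compositum of $K$ and the fields $k(A[p],\bmu_p)$ for $p\mid\#G$. Let $S_0$ be any finite set of places of $k$ which contains the infinite places, the primes dividing $N\cdot\#G\cdot\mathrm{disc}(k)$, and unramified primes representing every Frobenius class of $\Gal(k_0/k)$. A Galois extension of $k$ in which $S_0$ splits completely is totally real and linearly disjoint from $k_0$.

\begin{defn}
A finite solvable group $H$ is \emph{realisable} if it is the Galois group of an extension $F/k$ in which $S_0$ splits completely, and for which $L(A/F,1)\neq 0$.
\end{defn}

The trivial group is realisable. For any field $F'$ between $k$ and such an $F$, and any character $\psi$ of $G_{F'}$ of finite order, the function $L(A/F',\psi,s)$ is entire, by Hecke's theorem or by solvable base change \cite{La}. Descending through cyclic layers, we see that $L(A/F',1)\neq 0$. Hence \emph{quotients of realisable groups are realisable}.

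To prove our theorems, it suffices to show that $G$ is realisable for every choice of $S_0$. Indeed, we can exclude any finite number of fields $F\neq k$ by enlarging $S_0$.

For a pro-$p$ group $P$, put $P^{(1)}=P$ and $P^{(\nu+1)}=(P^{(\nu)})^p[P^{(\nu)},P]$. We say that $P$ has $p$-class at most $e$ if $P^{(e+1)}=1$. Its exponent then divides $p^e$.

\begin{defn}\label{defPm}
Let $P$ be a finite $p$-group of $p$-class at most $e$, with an action of a finite group $H$. Let $\mathcal{F}$ be the free pro-$p$ group on symbols $x_{i,y}$, for $1\leqslant i\leqslant m$ and $y\in P$. We put $P_m=\mathcal{F}/\mathcal{F}^{(e+1)}$, and let $h\in H$ act by $x_{i,y}\mapsto x_{i,h(y)}$. For $I\subset\{1,\dots,m\}$, define $\varphi_I:P_m\to P$ by
$$\varphi_I(x_{i,y})=y \ \text{ if } i\in I,\qquad \varphi_I(x_{i,y})=1 \ \text{ if } i\notin I.$$
\end{defn}

The group $P_m$ is finite. The maps $\varphi_I$ are $H$-equivariant, and are surjective for $I\neq\emptyset$.

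\begin{prop}\label{propfields}
Let $F/k$ be a Galois extension with group $H$ in which $S_0$ splits completely. Let $p\mid\#G$, and let $P$ and $e\geqslant 1$ be as in Definition \ref{defPm}. For every $m$, there exist a Galois extension $F_m/k$ containing $F$, with group $P_m\rtimes H$, and a finite set $Q$ of primes of $k$ disjoint from $S_0$, such that:
\begin{enumerate}
\item $S_0$ splits completely in $F_m$, and $F_m/F$ is unramified outside $Q$;
\item every $\fq\in Q$ splits completely in $F(\bmu_p)$, and $p\nmid\#A(\F_\fq)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $k''=F(A[p],\bmu_{p^e})$. Since $p$ is admissible and $F\cap k_0=k$, there is $g\in\Gal(k''/F(\bmu_p))$ such that $g-1$ is invertible on $A[p]$. As $g^p-1=(g-1)^p$ on $A[p]$, we may assume that the order of $g$ is prime to $p$.

Let $k'$ be the maximal Galois $p$-extension of $F(\bmu_p)$ inside $k''$. It is Galois over $k$ and contains $\bmu_{p^e}$. The group $\Gal(k''/k')$ contains $g$ and has no non-trivial quotient of $p$-power order, so $k''$ is linearly disjoint over $k'$ from every Galois $p$-extension of $k'$.

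Let $S$ consist of $S_0$ and the primes ramified in $k'$. Let $\T$ be the set of primes $\fq\notin S$ which split completely in $k'$ and satisfy $p\nmid\#A(\F_\fq)$. It contains all primes outside $S$ whose Frobenius in $k''$ is conjugate to $g$. By the \v{C}ebotarev density theorem, $\T$ therefore satisfies hypothesis (T) of Appendix A. Let $\Gal(k'/k)$ act on $P_m$ through $H$, and apply Theorem \ref{thmA}. Composing with the projection to $P_m\rtimes H$, we obtain the field $F_m$. The decomposition group of a place $v\in S$ is conjugate to its image in $H$. Hence it meets $P_m$ trivially, and it is trivial if $v\in S_0$. All other ramified primes lie in $\T$, and we take $Q$ to be the set of these.
\end{proof}

We identify $P_m$ with $\Gal(F_m/F)$, and write $F_I$ for the fixed field of $\ker\varphi_I$. For $I\neq\emptyset$, it is Galois over $k$ with group $P\rtimes H$. Our task is to show that $L(A/F_I,1)\neq 0$ for some $I\neq\emptyset$, provided that $L(A/F,1)\neq 0$ and $m$ is large.

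\section{Abelian Kernels.}

In this section, $A=E$ is a modular elliptic curve. Let $F/k$ be a totally real solvable extension, so that $E/F$ corresponds to a Hilbert newform of parallel weight $2$. For a good prime $\fq$ of $F$, put $a_\fq=\Nm\fq+1-\#E(\F_\fq)$. We use the following form of the theory of modular symbols (see \cite{Ma}, \cite{Di}).

\begin{lem}\label{lemsymbols}
There is a finitely generated subgroup $\mathcal{L}\subset\C$, depending only on $E$ and $F$, with the following property. Let $\fm$ be a square-free ideal of $F$ prime to $N\cdot\mathrm{disc}(F)$. Then there are $c_\sigma\in\mathcal{L}$, indexed by the narrow ray classes modulo $\fm$, such that $\theta(\psi)=\sum_\sigma c_\sigma\psi(\sigma)$ satisfies
$$\theta(1)=L(E/F,1)\prod_{\fq\mid\fm}(a_\fq-2),$$
and $\theta(\psi)=0$ for every totally even character $\psi$ modulo $\fm$ with $L(E/F,\psi,1)=0$.
\end{lem}

\begin{proof}
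Let $\phi$ be the adelic newform. Let $t$ be the ad\`ele whose component is the inverse of a uniformiser $\varpi_\fq$ at each $\fq\mid\fm$, and $0$ elsewhere. Consider the Hecke integral
$$\int_{\mathbb{A}_F^\times/F^\times}\phi\left(\begin{pmatrix}y&0\\0&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}\right)\psi(y)\,d^\times y,$$
where the group of finite unit id\`eles congruent to $1$ modulo $\fm$ has measure $1$. It equals $\sum_\sigma c_\sigma\psi(\sigma)$. Here $c_\sigma$ is, up to a fixed constant, the integral of the differential form attached to $\phi$ over a Borel--Moore cycle on the Hilbert modular variety of the level of $\phi$. This cycle is the image of $(F\otimes\mathbb{R})^\times_+$ modulo the totally positive units congruent to $1$ modulo $\fm$. As $\phi$ is cuspidal, $c_\sigma$ depends only on the homology class of the cycle. The homology group is finitely generated and does not depend on $\fm$, which gives $\mathcal{L}$.

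Unfolding shows that the integral is a multiple of $L(E/F,\psi,1)$. For $\psi=1$, let $L_\fq=\sum_{j\geqslant 0}W_j$ be the Euler factor at $\fq\mid\fm$ at $s=1$, where $W_j$ is the value of the normalised local Whittaker function at $\mathrm{diag}(\varpi_\fq^j,1)$. The sum of the additive character over the units modulo $\fq$ contributes $-1$ for $j=0$ and $\Nm\fq-1$ for $j>0$. The local integral is thus $(\Nm\fq-1)L_\fq-\Nm\fq=(a_\fq-2)L_\fq$. Dividing by a non-zero constant independent of $\fm$ gives the result.
\end{proof}

\begin{prop}\label{propab}
Let $H$ be realisable, let $p\mid\#G$, and let $P\neq 1$ be a finite abelian $p$-group with an action of $H$. Then $P\rtimes H$ is realisable.
\end{prop}

\begin{proof}
Let $F$ realise $H$, and let $\zeta$ be a root of unity whose order is the exponent of $P$. Let $\mathcal{M}\subset\C$ be the $\Z[\zeta]$-module generated by all products of $\#P$ elements of $\mathcal{L}$. It is finitely generated and torsion-free. Taking $\fm=1$ in Lemma \ref{lemsymbols}, we see that it contains $L(E/F,1)^{\#P}\neq 0$. We may therefore choose $m$ such that
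\begin{equation}\label{eqkrull}
L(E/F,1)^{\#P}\notin(1-\zeta)^m\mathcal{M}.
\end{equation}
Take $F_m$ and $Q$ from Proposition \ref{propfields}, and let $\fm$ be the product of the primes of $F$ above $Q$. For a character $\alpha$ of $P$, the character $\alpha\circ\varphi_I=\prod_{i\in I}\alpha\circ\varphi_{\{i\}}$ is totally even and tamely ramified, with conductor dividing $\fm$. Put $\Theta(I)=\prod_\alpha\theta(\alpha\circ\varphi_I)$. Multiplying out, we get
$$\Theta(I)=\sum_\xi b_\xi\prod_{i\in I}\zeta_{\xi,i},$$
where $b_\xi\in\mathcal{M}$ and the $\zeta_{\xi,i}$ are powers of $\zeta$, all independent of $I$. Hence
$$\sum_I(-1)^{\#I}\Theta(I)=\sum_\xi b_\xi\prod_{i=1}^m(1-\zeta_{\xi,i})\in(1-\zeta)^m\mathcal{M}.$$
Each $a_\fq-2$ with $\fq\mid\fm$ is prime to $p$, so $\Theta(\emptyset)\notin(1-\zeta)^m\mathcal{M}$ by \eqref{eqkrull}. Thus $\Theta(I)\neq 0$ for some $I\neq\emptyset$. For this $I$, we have $L(E/F_I,1)=\prod_\alpha L(E/F,\alpha\circ\varphi_I,1)\neq 0$.
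\end{proof}

This yields the first theorem of the introduction.

\begin{thm}
If $A$ is a modular elliptic curve and $G$ is semiabelian, then $G$ is realisable.
\end{thm}

\begin{proof}
We may assume that $G=BH$, with $B$ abelian and normal and $H$ a proper semiabelian subgroup. By induction on the order, $H$ is realisable. Let $B_1,\dots,B_s$ be the non-trivial Sylow subgroups of $B$, and put $H_0=H$ and $H_i=B_iH_{i-1}$. Then $H_i$ is a quotient of $B_i\rtimes H_{i-1}$, so Proposition \ref{propab} shows in turn that each $H_i$ is realisable.
\end{proof}

\section{Non-abelian Kernels.}

Now let $A$ be geometrically simple with complex multiplication. Fix a prime $p\mid\#G$ and a valuation $\ord_p$ on $\overline{\Q}\subset\C$ with $\ord_p(p)=1$. Let $R$ be its valuation ring. The group $\mathcal{L}$ of Lemma \ref{lemsymbols} depends on $F$ in a way we do not control. Our first aim is to prove a substitute which depends only on the degree of $F$.

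Let $M^+$ be a totally real field of degree $g$ and discriminant $d$. Let $\fm=N\fm'$, where $\fm'$ is an integral ideal of $M^+$ prime to $p$. Let $\mathcal{U}$ be the group of units of $M^+$ congruent to $1$ modulo $\fm$. These have norm $1$, since $N\geqslant 3$. For $z\in M^+\otimes\C=\C^g$, write $\Nm z=z_1\cdots z_g$. For an $\OO_{M^+}$-lattice $\Lambda\subset\C^g$ and $x\in\fm^{-1}\Lambda/\Lambda$, Hecke's Eisenstein series of weight one is defined by analytic continuation as
$$\EE(x,\Lambda)=\sum_{0\neq z\in(x+\Lambda)/\mathcal{U}}\frac{1}{\Nm z\,|\Nm z|^{2s}}\bigg|_{s=0}.$$
We have $\EE(cx,c\Lambda)=(\Nm c)^{-1}\EE(x,\Lambda)$ for $c\in(\C^\times)^g$. For a fractional ideal $\fa$ and $y\in\fm^{-1}\fa$, put
$$Z(y+\fa)=\sum_{0\neq u\in(y+\fa)/\mathcal{U}}\mathrm{sgn}(\Nm u)\,|\Nm u|^{-s}\bigg|_{s=0}.$$
Write $\mathbf{e}(z)=\exp(2\pi i\Tr z)$, and let $\fb^*$ denote the dual of an ideal $\fb$ under the trace. Poisson summation gives the following classical expansion (see \cite[Chapter III]{Katz} and \cite[\S 6]{DR}).

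\begin{fact}\label{factexp}
Let $\Lambda=\fa\tau+\fb$, with $\tau$ in the product of $g$ upper half planes, and let $x=x_1\tau+x_2$. Then $\EE(x,\Lambda)$ is holomorphic in $\tau$, and
$$\frac{\Nm\fb\sqrt{d}}{(-2\pi i)^g}\,\EE(x,\Lambda)=c_0+\sum_{(u,v)}\mathrm{sgn}(\Nm v)\,\mathbf{e}(vx_2+uv\tau).$$
The sum is over pairs in $(x_1+\fa)\times\fb^*$ with $uv$ totally positive, modulo $(u,v)\sim(\varepsilon u,\varepsilon^{-1}v)$ for $\varepsilon\in\mathcal{U}$. The constant term is given by
$$2^gc_0=Z(x_1+\fa)+\delta\sum_{v\in\fb^*/\fm\fb^*}\mathbf{e}(vx_2)\,Z(v+\fm\fb^*),$$
where $\delta=1$ if $x_1\in\fa$, and $\delta=0$ otherwise.
\end{fact}

\begin{lem}\label{lemint}
There is an integer $c\geqslant 0$, depending only on $p$, $N$ and $g$, with the following property. Let $X$ be an abelian scheme over $R$ with $X(\C)=\C^g/\Lambda$. Suppose that $\Omega_X\,dz_1\wedge\dots\wedge dz_g$ generates its module of invariant $g$-forms. Then $p^c\,\Omega_X^{-1}\EE(x,\Lambda)\in R$ for all $x\in\fm^{-1}\Lambda/\Lambda$.
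\end{lem}

\begin{proof}
We first bound the denominator of $c_0$. Given $y\in\fm^{-1}\fa$, put $\mathfrak{g}=y\OO_{M^+}+\fa$ and $\mathfrak{f}=\fa\mathfrak{g}^{-1}$, so that $\mathfrak{f}\mid\fm$. Let $u$ run over the elements of $y+\fa$ of a given signature, modulo the totally positive elements of $\mathcal{U}$. Then $u\mathfrak{g}^{-1}$ runs, with constant multiplicity, over the integral ideals in a narrow ray class modulo $\mathfrak{f}$. Hence $2^gZ(y+\fa)$ is an integral combination of values at $s=0$ of partial zeta functions of such classes.

By the theorem of Deligne--Ribet and Cassou-Nogu\`es (\cite{DR}, \cite{CN}; see \cite[Chapter IV, \S 6]{Tate}), these values become integral on multiplication by the number $w$ of roots of unity in the narrow ray class field modulo $\mathfrak{f}$. Choose a positive integer $n'\in\fm'$ prime to $p$, and put $a=1+p^2Nn'$. The Artin symbol of $(a)$ is trivial on this field, and it raises roots of unity of $p$-power order to the power $a^g$. Therefore $\ord_p(w)\leqslant\ord_p(a^g-1)=2+\ord_p(Ng)$. This gives an integer $c$ of the required kind with $p^cc_0\in R$ for all $\fa$, $\fb$ and $x$.

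Now consider the polynomial
\begin{equation}\label{eqpoly}
\prod_{x\in\fm^{-1}\Lambda/\Lambda}\bigl(T-p^c\EE(x,\Lambda)\bigr)=T^n+h_1(\Lambda)T^{n-1}+\dots+h_n(\Lambda),
\end{equation}
as $\Lambda$ varies among the lattices with a given polarisation module $\fc$. Each $h_j$ is a Hilbert modular form of level one and parallel weight $j$. That is, it is a section of $(\det\underline{\omega})^{\otimes j}$, whose value on $(\C^g/\Lambda,\,dz_1\wedge\dots\wedge dz_g)$ is $h_j(\Lambda)$. The Tate object has lattice $2\pi i(\fa\tau+\fb)$ and canonical $g$-form $\pm(\Nm\fb\sqrt{d})^{-1}dz_1\wedge\dots\wedge dz_g$. So Fact \ref{factexp} shows that the $q$-expansion of $h_j$ has coefficients in $R_0=R\cap\Q(\bmu_t)$ for some $t$.

By the $q$-expansion principle \cite[\S 1.2]{Katz}, $h_j$ is defined over $R_0$ on the locus of the moduli stack where the Lie algebra is locally free of rank one over $\OO_{M^+}$. The full moduli stack of $\fc$-polarised abelian schemes is a flat local complete intersection, and the complement of this smooth locus has codimension at least $2$ in each fibre \cite[\S 2]{DP}. Hence $h_j$ extends to the full stack over $R_0$.

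The $\OO_{M^+}$-action on $X(\C)$ and its $\fc$-polarisation, for a suitable $\fc$, are defined over $\overline{\Q}$. They extend to $X$, since homomorphisms between generic fibres extend to abelian schemes. So $X$ is an $R$-point of the stack, and $\Omega_X^{-j}h_j(\Lambda)\in R$ for all $j$. By \eqref{eqpoly}, the number $p^c\Omega_X^{-1}\EE(x,\Lambda)$ is a root of a monic polynomial over $R$, and so lies in $R$.
\end{proof}

For a finite set $Q$ of primes of $k$ not dividing $pN$, we write $L_Q$ for an $L$-series from which the Euler factors at all primes above $Q$ or dividing $N$ have been removed.

\begin{prop}\label{propunif}
There exist $\Omega\in\C^\times$ and constants $C(n)\geqslant 0$, depending only on $A$, $N$, $\ord_p$ and $n$, with the following property. Let $F'/k$ be a totally real extension of degree at most $n$, which is unramified above $p$ and linearly disjoint from $K$. Let $Q$ be as above. Then there are finitely many $\sigma_\xi\in G_{F'}^{\mathrm{ab}}$ and $c_\xi\in\overline{\Q}$, with $\ord_p(c_\xi)\geqslant -C(n)$, such that
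$$\frac{L_Q(A/F',\psi,1)}{\Omega^{[F':k]}}=\sum_\xi c_\xi\,\psi(\sigma_\xi)$$
for every character $\psi$ of $G_{F'}$ of $p$-power order which is unramified outside $Q$.
\end{prop}

\begin{proof}
Put $M=KF'$ and $n'=[F':k]=[M:K]$. Then $M$ is a CM field, with maximal real subfield $M^+$ of degree $g$, say. The series $L_Q(A/F',\psi,s)$ is the product, over the characters $\lambda$ of Section 2, of the Hecke $L$-series $L_Q(\lambda_M\psi_M,s)$. Here $\lambda_M=\lambda\circ\Nm_{M/K}$ and $\psi_M=\psi\circ\Nm_{M/F'}$. It suffices to prove the assertion for each factor, with a period $\Omega_\lambda$, and then to put $\Omega=\prod_\lambda\Omega_\lambda$.

There is a CM type $\Sigma$ of $K$ such that $\lambda((a))=\prod_{\sigma\in\Sigma}\overline{\sigma(a)}$ for $a\equiv 1\bmod N$. Choose an abelian scheme $A_0$ over $R$ with $A_0(\C)=\C^\Sigma/\OO_K$. This is possible because abelian varieties with complex multiplication have potentially good reduction. Let $\Omega_\lambda\bigwedge_{\sigma\in\Sigma}dz_\sigma$ generate its invariant forms of top degree.

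Embed $M$ in $\C^g$ by the CM type induced from $\Sigma$. Put $\fm'=\prod_{\fq\in Q}\fq\OO_{M^+}$ and $\fm=N\fm'$. As $\psi$ is tamely ramified, $\psi_M$ is a ray class character modulo $\fm$. If $u$ is a unit of $M$ congruent to $1$ modulo $\fm$, then $u/\overline{u}$ is a root of unity congruent to $1$ modulo $N$, and so $u\in\mathcal{U}$.

Let $\fa$ run over integral ideals of $M$, prime to $p\fm$, which represent the ray classes modulo $\fm$. The integral ideals in the class of $\fa$ are the $z\fa$ with $z\in(1+\fm\fa^{-1})/\mathcal{U}$. Hence
\begin{equation}\label{eqL}
L_Q(\lambda_M\psi_M,1)=\sum_\fa\psi_M(\fa)\,\frac{\lambda_M(\fa)}{\Nm\fa}\,N^{-g}\,\EE(N^{-1},\Lambda_\fa),\qquad\Lambda_\fa=\fm'\fa^{-1}.
\end{equation}
The factor $\lambda_M(\fa)/\Nm\fa$ is a unit of $R$.

The abelian scheme $X=A_0\otimes_{\OO_K}\Lambda_\fa$ has complex points $\C^g/\Lambda_\fa$. Choose $e_1,\dots,e_{n'}\in\Lambda_\fa$ spanning an $\OO_K$-submodule of index prime to $p$. They define an isogeny $A_0^{n'}\to X$ of degree prime to $p$. On tangent spaces, its determinant is $\pm\prod_{\sigma\in\Sigma}\det(\sigma'(e_i))$, where $\sigma'$ runs over the extensions of $\sigma$ to $M$. This is a unit of $R$, since $\Lambda_\fa$ is prime to $p$ and $M/K$ is unramified above $p$. We may thus take $\Omega_X=\Omega_\lambda^{n'}$ in Lemma \ref{lemint}. As $g$ is bounded in terms of $n$, the result follows from \eqref{eqL}.
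\end{proof}

Now let $F$ realise a group $H$, and let $P\neq 1$ be any finite $p$-group with an action of $H$. Put $r=\#P-1$. The regular representation over $\F_p$ embeds $P$ in the group $U$ of upper unitriangular matrices in $\mathrm{GL}_{r+1}(\F_p)$. We do not need $H$ to act on $U$.

For $1\leqslant j\leqslant r$, let $B_j$ consist of those $u\in U$ for which $u-1$ is supported in the positions $(a,b)$ with $a\leqslant j<b$. It is an elementary abelian normal subgroup. The product $B_1\cdots B_r$ is a subgroup which contains all the elementary matrices of $U$, so it equals $U$. For each $y\in P$, fix a factorisation
$$y=y_1\cdots y_r,\qquad y_j\in B_j.$$

In Definition \ref{defPm}, take $e$ to be at least the $p$-class of $U$. Then any map from the generators of $P_m$ to $U$ extends to a homomorphism. Let $F_m$ and $Q$ be as in Proposition \ref{propfields}, and let $\mathrm{Reg}$ denote the complex regular representation of $U$.

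\begin{defn}
For an $r$-tuple $\mathbf{I}=(I_1,\dots,I_r)$ of subsets of $\{1,\dots,m\}$, let $\pi_{\mathbf{I}}:P_m\to U$ send $x_{i,y}$ to the product, in increasing order of $j$, of those $y_j$ for which $i\in I_j$. Put
$$\Phi(\mathbf{I})=\frac{L_Q(A/F,\mathrm{Reg}\circ\pi_{\mathbf{I}},1)}{\Omega^{[F:k]\#U}}.$$
\end{defn}

Note that $\pi_{(I,\dots,I)}=\varphi_I$. By the Artin formalism,
\begin{equation}\label{eqdiag}
\Phi(I,\dots,I)=\left(\frac{L_Q(A/F_I,1)}{\Omega^{[F_I:k]}}\right)^{\#U/[F_I:F]}.
\end{equation}
Put $C=\#U\cdot C([F:k]\#U)$. This constant does not depend on $m$, $F_m$ or $Q$.

\begin{lem}\label{lemsep}
Fix $j$, and fix the sets $I_l$ for all $l\neq j$. Then there are finitely many $b_\xi\in\overline{\Q}$ with $\ord_p(b_\xi)\geqslant -C$, and $\zeta_{\xi,i}\in\bmu_p$, such that for every $I_j$ we have
$$\Phi(\mathbf{I})=\sum_\xi b_\xi\prod_{i\in I_j}\zeta_{\xi,i}.$$
\end{lem}

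\begin{proof}
Write $I=I_j$, $B=B_j$ and $\pi_I=\pi_{\mathbf{I}}$. Since $B$ is normal, $\pi_I$ modulo $B$ is independent of $I$. Thus $\kappa_I(w)=\pi_I(w)\pi_\emptyset(w)^{-1}$ defines a $1$-cocycle of $P_m$ with values in $B$, for the action by conjugation through $\pi_\emptyset$. Its value at $x_{i,y}$ is $1$ if $i\notin I$. If $i\in I$, the value is a conjugate of $y_j$ which does not otherwise depend on $I$. A cocycle is determined by its values on generators, so
$$\kappa_I=\prod_{i\in I}\kappa_{\{i\}}.$$
Let $W=\pi_\emptyset^{-1}(B)$, and let $F'\subset F_m$ be its fixed field. The group $W$ acts trivially on $B$, so the restriction of each $\kappa_{\{i\}}$ to $W$ is a homomorphism. For a character $\alpha$ of $B$, we therefore have an identity of characters of $W$,
\begin{equation}\label{eqchars}
\alpha\circ\pi_I=(\alpha\circ\pi_\emptyset)\prod_{i\in I}(\alpha\circ\kappa_{\{i\}}).
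\end{equation}

Now $\mathrm{Reg}=\bigoplus_\alpha\Ind_B^U\alpha$, and conjugation by $U$ permutes the characters $\alpha$. Mackey's formula shows that $\mathrm{Reg}\circ\pi_I$ is the sum of $t$ copies of $\bigoplus_\alpha\Ind_W^{P_m}(\alpha\circ\pi_I)$, where $t=[U:B]/[F':F]$. Hence
$$\Phi(\mathbf{I})=\prod_\alpha\left(\frac{L_Q(A/F',\alpha\circ\pi_I,1)}{\Omega^{[F':k]}}\right)^t.$$
In particular, $\Phi(\mathbf{I})$ is well defined. There are $t\,\#B\leqslant\#U$ factors. We have $[F':k]\leqslant[F:k]\#U$, and Proposition \ref{propunif} applies to $F'$ because $S_0$ splits completely in $F_m$. Substituting \eqref{eqchars} and multiplying out gives the lemma.
\end{proof}

We can now pass from the separate variables to the diagonal.

\begin{thm}\label{thmcong}
We have
$$\ord_p\Biggl(\sum_{I\subset\{1,\dots,m\}}(-1)^{\#I}\,\Phi(I,\dots,I)\Biggr)\geqslant\frac{m}{r(p-1)}-C.$$
\end{thm}

\begin{proof}
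For $\mathbf{J}=(J_1,\dots,J_r)$, put
$$\Delta(\mathbf{J})=\sum_{I_1\subset J_1,\dots,I_r\subset J_r}(-1)^{\sum_l\#(J_l\setminus I_l)}\,\Phi(\mathbf{I}).$$
Fix $j$, and carry out the sum over $I_j$ first. By Lemma \ref{lemsep}, it has the form $\pm\sum_\xi b_\xi\prod_{i\in J_j}(\zeta_{\xi,i}-1)$. Since $j$ is arbitrary, we obtain
$$\ord_p\Delta(\mathbf{J})\geqslant\frac{\max_j\#J_j}{p-1}-C.$$
By M\"obius inversion, $\Phi(I,\dots,I)$ is the sum of the $\Delta(\mathbf{J})$ with $J_1\cup\dots\cup J_r\subset I$. It follows that
$$\sum_I(-1)^{m-\#I}\,\Phi(I,\dots,I)=\sum_{J_1\cup\dots\cup J_r=\{1,\dots,m\}}\Delta(\mathbf{J}).$$
In every term on the right, some $J_j$ has at least $m/r$ elements.
\end{proof}

\begin{prop}\label{propnonab}
The group $P\rtimes H$ is realisable.
\end{prop}

\begin{proof}
The number $L_\emptyset(A/F,1)/\Omega^{[F:k]}$ is algebraic by Proposition \ref{propunif}. It is non-zero, because $L(A/F,1)\neq 0$ and the Euler polynomials at the primes dividing $N$ do not vanish at $s=1$. Each $\fq\in Q$ splits completely in $F$. Removing the Euler factor at a prime of $F$ above $\fq$ multiplies the $L$-value by $\#A(\F_\fq)/\Nm\fq^{\dim A}$, which is a unit at $p$. By \eqref{eqdiag}, the valuation of $\Phi(\emptyset,\dots,\emptyset)$ is therefore finite and independent of $m$.

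Choose $m$ so that the bound in Theorem \ref{thmcong} exceeds this valuation. Then $\Phi(I,\dots,I)\neq 0$ for some $I\neq\emptyset$, and \eqref{eqdiag} gives $L(A/F_I,1)\neq 0$.
\end{proof}

The main theorem now follows.

\begin{thm}
If $A$ is geometrically simple with complex multiplication, then the solvable group $G$ is realisable.
\end{thm}

\begin{proof}
We use induction on $\#G$, and may assume that $G\neq 1$. The Fitting subgroup of a non-trivial finite solvable group is not contained in its Frattini subgroup. So there are a normal $p$-subgroup $P$ and a maximal subgroup $H$ of $G$ with $P\not\subset H$. Then $G=PH$ is a quotient of $P\rtimes H$. The group $H$ is realisable by induction, and Proposition \ref{propnonab} completes the proof.
\end{proof}

\appendix

\section{Shafarevich's theorem with restricted ramification}

In the usual form of Shafarevich's theorem \cite[Theorem 9.6.7]{NSW}, the new ramified primes split completely in a given field. We need them to have non-trivial Frobenius in $k(A[p])$, so we give a proof. It follows the plan of Shafarevich, as presented in \cite{SW} and \cite[Chapter IX]{NSW}. In particular, the shrinking of obstructions, and the pigeonhole argument with two or three primes, come from there.

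Let $e\geqslant 1$, and let $k'/k$ be a finite Galois extension of number fields containing $\bmu_{p^e}$. In this appendix, $H=\Gal(k'/k)$. Let $S$ be a finite set of places of $k$ which contains the infinite places, those above $p$, and those ramified in $k'$. Let $\T$ be a set of primes outside $S$, all of which split completely in $k'$. We assume:
\begin{enumerate}
\item[(T)] If $D/k'$ is a finite $p$-extension, Galois over $k$, then every element of $\Gal(D/k')$ is the Frobenius of infinitely many primes of $D$ above $\T$.
\end{enumerate}

Let $P$ be a finite $p$-group with an action of $H$. All homomorphisms $\rho:G_k\to P\rtimes H$ below are assumed to lift the projection $G_k\to H$. We call $\rho$ a \emph{Scholz homomorphism} if it is surjective and satisfies the following conditions on the decomposition groups $G_v$.
\begin{enumerate}
\item[(a)] For $v\in S$, the map $\rho|_{G_v}$ is conjugate under $P$ to the map $G_v\to H\subset P\rtimes H$.
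\item[(b)] If $v\notin S$ is ramified, then $v\in\T$ and $\rho(G_v)$ is cyclic.
\end{enumerate}
This property passes to $H$-equivariant quotients of $P$.

\begin{thm}\label{thmA}
If $P$ has $p$-class at most $e$, then there is a Scholz homomorphism $G_k\to P\rtimes H$.
\end{thm}

We need two lemmas. Let $f$ be a function on the subsets $I$ of $\{1,\dots,m\}$, with values in an $\F_p$-vector space. We say that $f$ has degree at most $d$ if it is a polynomial of degree at most $d$ in the variables $t_i$, where $t_i=1$ for $i\in I$ and $t_i=0$ otherwise. Equivalently, $\sum_{I\subset J}(-1)^{\#I}f(I)=0$ whenever $\#J>d$.

\begin{lem}\label{lemshrink}
Put $d=(\#P)^2$.
\begin{enumerate}
\item For $w,w'\in P_m$ and any function $h$ on $P\times P$ with values in an $\F_p$-vector space, the function $I\mapsto h(\varphi_I(w),\varphi_I(w'))$ has degree at most $d$.
\item Let $f$ have degree at most $d$, with values in a space of dimension $s$, and let $f(\emptyset)=0$. If $m>(p-1)sd$, then $f(I)=0$ for some $I\neq\emptyset$.
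\end{enumerate}
\end{lem}

\begin{proof}
Write $(w,w')$ as a product of elements $(x_{i,y},1)$ and $(1,x_{i,y})$. In $\F_p[P\times P]$, the image of each factor under $\varphi_I$ has the form $1+t_i(u-1)$, with $u\in P\times P$ independent of $I$. The $d$-th power of the augmentation ideal is zero, so the product has degree at most $d$. Extending $h$ linearly gives (1). For (2), put $t_i=z_i^{p-1}$ and apply the Chevalley--Warning theorem.
\end{proof}

\begin{lem}\label{lemkummer}
Let $D/k'$ be a finite $p$-extension which is Galois over $k$ and unramified outside a finite set $S'\supset S$. Let $\fQ_0$ be a prime of $k'$ above $S'\setminus S$ which is unramified in every subextension of $D/k'$ that is cyclic of degree $p$. Then there are $\alpha\in k'^\times$ and a non-empty finite set $\mathcal{Q}$ of primes of $k'$ with the following properties.
\begin{enumerate}
\item The primes in $\mathcal{Q}$ lie above distinct primes of $\T\setminus S'$ which split completely in $D$.
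\item The valuation of $\alpha$ is prime to $p$ at the primes in $\mathcal{Q}$, and is divisible by $p$ at all other primes.
\item $\alpha$ is not a $p$-th power at $\fQ_0$, but is a $p$-th power at all other places above $S'$.
\item $\alpha$ is a $p$-th power at $\sigma\fQ$, for all $\fQ\in\mathcal{Q}$ and all $\sigma\in H\setminus\{1\}$.
\end{enumerate}
The same holds if no prime $\fQ_0$ is given, with $\alpha$ a $p$-th power at all places above $S'$.
\end{lem}

\begin{proof}
Let $u$ be a unit at $\fQ_0$ which is not a $p$-th power. If no $\fQ_0$ is given, omit all reference to $u$ below. Let $V\subset k'^\times/k'^{\times p}$ be the finite group of classes whose valuations outside $S'$ are divisible by $p$. Given a prime $\fQ$ not above $S'$, we look for $\alpha_\fQ\in k'^\times$ such that:
\begin{itemize}
\item $\alpha_\fQ$ equals $u$ modulo $p$-th powers at $\fQ_0$, and is a $p$-th power at the other places above $S'$;
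\item its valuation is $1$ modulo $p$ at $\fQ$, and $0$ modulo $p$ elsewhere.
\end{itemize}
The group $k'^\times/k'^{\times p}$ is its own annihilator, under the Hilbert symbol, in the id\`eles modulo $p$-th powers. Hence $\alpha_\fQ$ exists if and only if
$$(u,\beta)_{\fQ_0}\,(\varpi_\fQ,\beta)_\fQ=1\quad\text{for all }\beta\in V.$$
This prescribes the Frobenius of $\fQ$ in $k'(V^{1/p})$. If $\beta^{1/p}\in D$, then $p\mid\ord_{\fQ_0}(\beta)$ by hypothesis, and so $(u,\beta)_{\fQ_0}=1$. The condition is therefore compatible with $\fQ$ splitting completely in $D$.

We shall choose a sequence $\fQ_1,\fQ_2,\dots$ of primes satisfying both conditions, above distinct primes of $\T\setminus S'$. Put $\alpha_i=\alpha_{\fQ_i}$, and define functions $b_{ij}:H\setminus\{1\}\to\bmu_p$ by the power residue symbols
$$b_{ij}(\sigma)=\left(\frac{\alpha_i}{\sigma\fQ_j}\right)_p.$$
We write these functions additively, and put $b^*(\sigma)=\sigma(b(\sigma^{-1}))$. The Hilbert symbol of $\alpha_i$ and $\sigma\alpha_j$ is trivial except possibly at $\fQ_i$ and $\sigma\fQ_j$, so the product formula gives $b_{ij}=b_{ji}^*$. In particular, $s_i=b_{ii}$ satisfies $s_i=s_i^*$.

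When we choose $\fQ_j$, we may prescribe all the $b_{ij}$ with $i<j$ arbitrarily. Indeed, among the extensions $k'((\sigma\alpha_i)^{1/p})$ and $D(V^{1/p})$, only $k'((\sigma\alpha_i)^{1/p})$ ramifies at $\sigma\fQ_i$. So the Frobenius conditions are independent, and (T) applies to the compositum.

Suppose that $p$ is odd. Prescribe $b_{ij}=-s_i$, and take $i<j$ with $s_i=s_j$. Then $b_{ij}+s_j=0$ and $s_i+b_{ji}=0$. Thus $\alpha=\alpha_i\alpha_j$ and $\mathcal{Q}=\{\fQ_i,\fQ_j\}$ have the required properties.

Suppose that $p=2$. We claim that $s_i(\sigma)=0$ whenever $\sigma$ has order $2$. Let $k_1$ be the fixed field of $\sigma$. The action of $G_{k_1}$ on $\pm\sqrt{\alpha_i}$, $\pm\sqrt{\sigma\alpha_i}$ gives a homomorphism to the dihedral group of order $8$. The obstruction to lifting it to the dihedral group of order $16$ is an element of the Brauer group of $k_1$. At a place above $S$, the local image is trivial or is generated by a reflection, so the obstruction vanishes. At the remaining places not below $\fQ_i$, the homomorphism is unramified, so the obstruction again vanishes. By reciprocity, there is also a lift at the place below $\fQ_i$. This lift is tame. Its inertia group is generated by a reflection $\tau$, which lifts the element changing the sign of $\sqrt{\alpha_i}$ alone. Since $\tau$ has order $2$, Frobenius commutes with it. But the centraliser of $\tau$ in the group of order $16$ has the same image as $\langle\tau\rangle$ in the group of order $8$. So Frobenius fixes $\sqrt{\sigma\alpha_i}$, which proves the claim.

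For every value $s$ of the $s_i$, we can therefore fix a function $t(s)$ with $s=t(s)+t(s)^*$. When choosing $\fQ_j$, prescribe $b_{ij}=t(s_i)$ if there is no $i'$ with $i<i'<j$ and $s_{i'}=s_i$. Otherwise prescribe $b_{ij}=t(s_i)^*$. Let $i<j<l$ be three consecutive occurrences of one value $s$, and put $t=t(s)$. Then $b_{ij}=b_{jl}=t$ and $b_{il}=t^*$, so
$$s+b_{ji}+b_{li}=b_{ij}+s+b_{lj}=b_{il}+b_{jl}+s=0.$$
We take $\alpha=\alpha_i\alpha_j\alpha_l$ and $\mathcal{Q}=\{\fQ_i,\fQ_j,\fQ_l\}$.
\end{proof}

We use the lemma as follows. Let $Y$ be an $\F_p[H]$-module and $y\in Y$. Let $\chi:G_{k'}\to\F_p$ be the Kummer character of $\alpha$, for a fixed generator of $\bmu_p$, and put
$$\varepsilon_y=\mathrm{cor}_{k'/k}(\chi\otimes y)\in H^1(k,Y).$$
At the prime below $\fQ_0$, this class is an unramified homomorphism sending Frobenius to a fixed non-zero multiple of $y$. At the other places of $S'$ it is trivial. At the primes below $\mathcal{Q}$, both the decomposition group and the inertia group have image $\langle y\rangle$. Everywhere else it is unramified.

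\begin{proof}[Proof of Theorem \ref{thmA}]
We prove the theorem for all $P$ of $p$-class at most $\nu$, by induction on $\nu\leqslant e$.

For $\nu=1$, start with the map $G_k\to H\subset P\rtimes H$. Twist it successively by classes $\varepsilon_y$, where $y$ runs over a set of generators of $P$. At each stage, apply Lemma \ref{lemkummer} without $\fQ_0$, taking for $D$ the field constructed so far. Conditions (a) and (b) are preserved, and at the end the inertia groups generate $P$.

Now let $\nu\geqslant 2$. Form $P_m$ as in Definition \ref{defPm}, with $\nu$ in place of $e$. Put $Y=P^{(\nu)}$ and $Y_m=P_m^{(\nu)}$. These subgroups are central, they are $\F_p[H]$-modules, and $\varphi_I(Y_m)\subset Y$.

We first observe that a Scholz homomorphism $\overline{\rho}$ for $P_m/Y_m$ has, at every place $v$, a local lift $\rho_v:G_v\to P_m\rtimes H$ which satisfies (a) and (b). This is clear for $v\in S$. At an unramified prime outside $S$, we take an unramified lift. At the remaining primes, $\overline{\rho}$ is a homomorphism from the pro-$p$ completion of $k_v^\times$ to a cyclic subgroup of $P_m/Y_m$. This completion is $\Z_p\times\Z/p^{e'}\Z$ with $e'\geqslant e$. So $\overline{\rho}$ lifts to the cyclic group generated by any lift of a generator.

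\emph{Step 1. For every $P$ of $p$-class at most $\nu$, there is a homomorphism $G_k\to P\rtimes H$ whose reduction modulo $Y$ is Scholz.}

By induction, there is a Scholz homomorphism $\overline{\rho}$ for $P_m/Y_m$. The obstruction $o\in H^2(k,Y_m)$ to lifting it is everywhere locally trivial. The obstruction to lifting $\varphi_I\circ\overline{\rho}$ to $P\rtimes H$ is $(\varphi_I)_*o$. It lies in $\Sha^2(k,Y)$, which is finite and independent of $m$. It depends linearly on $\varphi_I|_{Y_m}$, so it has degree at most $d$ in $I$ by Lemma \ref{lemshrink}(1), and it vanishes for $I=\emptyset$. For large $m$, Lemma \ref{lemshrink}(2) shows that it vanishes for some $I\neq\emptyset$.

\emph{Step 2. Correction at the old primes.}

Apply Step 1 to the group $P_m$, with $m$ large, to obtain $\rho:G_k\to P_m\rtimes H$ with Scholz reduction $\overline{\rho}$. Let $S_1$ consist of $S$ and the primes at which $\rho$ ramifies. For $v\in S_1$, write $\rho_v=b_v\cdot\rho|_{G_v}$, where $b_v$ is a cocycle with values in $Y_m$. Put $\Gamma=(P/Y)\rtimes H$ and $Y^*=\Hom(Y,\bmu_p)$. Let $\gamma$ run over cocycles representing a basis of $H^1(\Gamma,Y^*)$, and put
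$$f_\gamma(I)=\sum_{v\in S_1}\mathrm{inv}_v\bigl((\varphi_I\circ b_v)\cup(\gamma\circ\varphi_I\circ\overline{\rho})\bigr)\in\tfrac{1}{p}\Z/\Z.$$
The value of this cup product at a pair $(g,g')\in G_v^2$ depends on $I$ only through the images under $\varphi_I$ of two elements of $P_m$, namely $b_v(g)$ and the $P_m$-component of $\rho(g')$. Hence $f_\gamma$ has degree at most $d$. We have $f_\gamma(\emptyset)=0$, and the number of $\gamma$ is independent of $m$. So there is an $I\neq\emptyset$ with $f_\gamma(I)=0$ for all $\gamma$.

Let $\overline{D}$ be the field cut out by $\varphi_I\circ\overline{\rho}$, so that $\Gal(\overline{D}/k)=\Gamma$. Let $\T'$ be the set of primes in $\T\setminus S_1$ which split completely in $\overline{D}$. If a class in $H^1(k,Y^*)$ is locally trivial on $\T'$, then its restriction to $G_{\overline{D}}$ is a homomorphism which vanishes by (T). Such a class therefore comes from $H^1(\Gamma,Y^*)$, and so it is orthogonal to the family $(\varphi_I\circ b_v)_{v\in S_1}$. By Poitou--Tate duality \cite[Lemma 9.2.2]{NSW}, this orthogonality means that the family is the localisation of a class $\varepsilon\in H^1(k,Y)$ which is unramified outside $S_1\cup\T'$.

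Put $\rho'=\varepsilon\cdot(\varphi_I\circ\rho)$. It is surjective, since $Y$ lies in the Frattini subgroup of $P$. It satisfies (a) and (b), except that at finitely many ramified primes $v\in\T'$ the group $\rho'(G_v)\subset Y$ may fail to be cyclic.

\emph{Step 3. Correction at the new primes.}

Let $v$ be such a prime, and let $\fQ_0$ be a prime of $k'$ above it. Let $D$ be the field cut out by $\rho'$, and let $S'$ consist of $S$ and the primes ramified in $D$. The cyclic subextensions of $D/k'$ of degree $p$ lie in $\overline{D}$, where $\fQ_0$ splits. So Lemma \ref{lemkummer} applies.

Choose $y\in Y$ so that the twist of $\rho'$ by $\varepsilon_y$, viewed at $v$ as a homomorphism $k_v^\times\to Y$, kills a uniformiser. Its image at $v$ is then the image of the local units, which is cyclic. At the other places of $S'$, the homomorphism changes only by conjugation by an element of $Y$. The newly ramified primes lie in $\T$ and split completely in $D$, so their decomposition groups are cyclic. The reduction modulo $Y$ is unchanged. Thus the number of primes at which (b) fails has decreased, and repeating this step completes the proof.
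\end{proof}

\section{Examples}

\begin{lem}\label{lemB1}
A prime $p$ is admissible for an elliptic curve $E/k$ if and only if $E(k(\bmu_p))$ has no point of order $p$.
\end{lem}

\begin{proof}
The condition is clearly necessary. Conversely, the image of $G_{k(\bmu_p)}$ lies in $\mathrm{SL}_2(\F_p)$. If each of its elements has a non-zero fixed point, then each is unipotent. The image is then a $p$-group, and so fixes a point of order $p$.
\end{proof}

In particular, if $E$ is an elliptic curve over $\Q$ with $L(E,1)\neq 0$ and no rational isogeny of prime degree, then the first theorem applies to every semiabelian group.

\begin{lem}\label{lemB2}
Let $\ell$ be an odd prime, and let $a$ be an integer which is exactly divisible by two distinct primes not dividing $2\ell$. Then every prime is admissible for the Jacobian $J/\Q$ of the curve $y^2=x^\ell+a$.
\end{lem}

\begin{proof}
Given $p$, let $q\neq p$ be one of the two primes. Over $\Q(a^{1/(2\ell)})$, the curve becomes isomorphic to $y^2=x^\ell+1$, which has good reduction at $q$. So a generator of tame inertia at $q$ acts on $J[p]$ through an automorphism $(x,y)\mapsto(\zeta x,-y)$, with $\zeta$ a primitive $\ell$-th root of unity. This is the element $-\zeta$ of $\Z[\zeta]\subset\mathrm{End}(J_{\overline{\Q}})$. It has no non-zero fixed point, because $1+\zeta$ is a unit. Finally, inertia at $q$ acts trivially on $\bmu_p$.
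\end{proof}

The variety $J$ is geometrically simple of dimension $(\ell-1)/2$, with complex multiplication by $\Q(\bmu_\ell)$ \cite[\S 8.4]{Shi}. Hence, if $L(J,1)\neq 0$, every non-trivial finite solvable group is the Galois group of infinitely many totally real fields $F$ with $L(J/F,1)\neq 0$. For $\ell=3$, the hypothesis $L(J,1)\neq 0$ holds for infinitely many of these curves, by the non-vanishing of quadratic twists \cite{FH}.

\end{document}
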